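\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\CRT}{\mathcal T_{\mathsf e}}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}

\begin{document}
\title[Graph limits of random partial $k$-trees]{Graph limits of random partial $k$-trees with given connectivity and number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $k\ge2$ and $1\le t\le k$, and choose a graph uniformly from the labelled $t$-connected partial $k$-trees with $n$ vertices and $m$ edges. We prove that if $m/n\to\alpha\in(\max\{1,t/2\},k]$, then this graph, scaled by $\kappa(\alpha)/\sqrt n$, converges to the Continuum Random Tree. The interval contains every possible edge density except the smallest one. The function $\kappa$ is continuous, and $\kappa(k)$ is the constant $kH_k/2$ that Drmota, Jin and Stufler found for $k$-trees. We also obtain the local limit, both limits when $m$ is not prescribed, and the asymptotic number of $t$-connected partial $k$-trees.
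\end{abstract}

{\bf\small Keywords}: {\small partial $k$-trees, tree-width, clique separators, Continuum Random Tree, local limit}

\section{Introduction and main results}

Start with a $k$-clique and repeatedly join a new vertex to all vertices of an existing $k$-clique. The resulting graphs are the \emph{$k$-trees}. Their subgraphs are the \emph{partial $k$-trees}, that is, the graphs of tree-width at most $k$. Following \cite{DJS}, we call a $k$-clique a \emph{front} and a $(k+1)$-clique a \emph{hedron}.

Labelled $k$-trees were counted by Beineke and Pippert \cite{BP}. Partial $2$-trees are the series-parallel graphs, counted in \cite{BGKN}. For $k\ge3$ there are bounds on the number of partial $k$-trees \cite{BNS}, asymptotic formulas for the chordal ones \cite{CDNR}, and a polynomial-time counting algorithm \cite{Zou}. The last paper records the asymptotic enumeration as an open problem.

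Aldous \cite{Ald} showed that large random trees converge, after rescaling, to the Continuum Random Tree (CRT) $\CRT$. Drmota, Jin and Stufler \cite{DJS} proved this for random $k$-trees, with scaling factor $kH_k/(2\sqrt n)$, where $H_k=1+\frac12+\dots+\frac1k$. Their theorem also covers \emph{$\Omega$-$k$-trees}, in which the number of hedra containing any front must lie in a given set $\Omega$. They conjectured that random connected partial $k$-trees converge to the CRT, and that they converge locally around a random front.

The CRT has since been found as the limit of unlabelled $k$-trees \cite{JS} and of $t$-connected chordal graphs of bounded tree-width \cite{CS}. It is also the limit of connected series-parallel graphs \cite{PSW} and of $2$-connected series-parallel maps \cite{ABSST}. Closest to the present work, Kang, Salvy, Stufler and Wdowinski \cite{KSSW} obtained the scaling limit and the local limit of connected series-parallel graphs with $\alpha n+O(\sqrt n)$ edges, for fixed $1<\alpha<2$.

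We treat every tree-width, every connectivity and all edge densities but the smallest. Fix $k\ge2$ and $1\le t\le k$. Let $\cP_n$ be the set of $t$-connected partial $k$-trees on $\{1,\dots,n\}$, and let $\cP_{n,m}$ consist of those with $m$ edges. Let $\sP_n$ and $\sP_{n,m}$ be uniform elements of these sets. With $\alpha_0=\max\{1,t/2\}$, the number of edges necessarily satisfies
\[
\alpha_0n-1\le m\le kn-\binom{k+1}2 .
\]

\begin{theorem}\label{T:crt}
There is a continuous function $\kappa=\kappa_{t,k}:(\alpha_0,k]\to(0,\infty)$ with $\kappa(k)=kH_k/2$ such that the following holds. If $m=m(n)\le kn-\binom{k+1}2$ and $m/n\to\alpha\in(\alpha_0,k]$, then
\[
\Big(\sP_{n,m},\frac{\kappa(\alpha)}{\sqrt n}\,d_{\sP_{n,m}}\Big)\xrightarrow{d}(\CRT,d_{\CRT})
\]
in the Gromov--Hausdorff--Prokhorov sense, where $\sP_{n,m}$ carries the uniform measure on its vertices. Moreover, there is $\alpha_*\in(\alpha_0,k)$ such that $\sP_n$ has $(\alpha_*+o_p(1))n$ edges and satisfies the same limit theorem with $\alpha=\alpha_*$.
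\end{theorem}

For $m=kn-\binom{k+1}2$ this is the theorem of \cite{DJS} for $k$-trees. We see that neither the limit nor the constant changes when $o(n)$ edges are missing. For $t=1$, the statement on $\sP_n$ is Conjecture~1 of \cite{DJS}, and the case $(t,k)=(1,2)$, $\alpha<2$ contains the scaling limit of \cite{KSSW}. For $t\le2$ the value $\alpha=\alpha_0$ cannot be included. Indeed, $\sP_{n,n}$ is a cycle if $t=2$, and if $t=1$ it is a uniform connected unicyclic graph, whose limit is not a tree \cite{ABG}. We leave open the case $t\ge3$, $\alpha=t/2$.

Our second result contains Conjecture~2 of \cite{DJS} as the case of $\sP_n$ with $t=1$. Local limits for subcritical graph classes were found in \cite{GW,Stu}.

\begin{theorem}\label{T:local}
Under the assumptions of Theorem~\ref{T:crt}, $\sP_{n,m}$ has a front with high probability. Rooted at a uniform front, it converges in the local weak sense to an infinite, locally finite partial $k$-tree $\sP_{\infty,\alpha}$, whose law depends only on $t,k,\alpha$. The same holds for $\sP_n$, with $\alpha=\alpha_*$.
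\end{theorem}

\begin{theorem}\label{T:count}
There are constants $g,\rho>0$, depending on $t$ and $k$, such that $|\cP_n|\sim g\,n^{-5/2}\rho^{-n}n!$.
\end{theorem}

Theorem~\ref{T:crt} extends the case $\Omega=\mathbb N_0$ of \cite{DJS}. The analogous extension for general $\Omega$ is false, already when a single edge is missing.

\begin{proposition}\label{P:omega}
Choose a graph uniformly from the partial $3$-trees on $\{1,\dots,n\}$ with $3n-7$ edges in which every front lies in at most two hedra. With high probability its diameter is $O(\log n)$.
\end{proposition}

With $3n-6$ edges the same description gives the $\{0,1,2\}$-$3$-trees, which converge to the CRT by \cite{DJS}.

The main difficulty is that a partial $k$-tree may lie in many $k$-trees, so the coding trees of \cite{DS,DJS} do not apply. We cut the graph only along fronts that separate it, in the manner of the clique separator decomposition of Tarjan and Leimer \cite{Tar,Lei}. We do not determine the remaining parts, which we call cores, and so our constants are not explicit in general. Instead we prove that the size of a core has exponential tails, uniformly up to the density $k$. This step is a finite-size argument in the spirit of Simon and Lieb \cite{Sim,Lieb}, and of Madras's divide-and-conquer bound for lattice trees \cite{Mad}. The comparison of graph distances with tree distances along a spine follows \cite{PSW,DJS,CS}. The edge density is tuned by an exponential tilt, as in \cite{KSSW}.

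Section~\ref{S:comb} sets up the decomposition and its Boltzmann sampler. Section~\ref{S:core} bounds the cores and proves Theorem~\ref{T:count}. Theorems~\ref{T:crt} and~\ref{T:local} and Proposition~\ref{P:omega} are proved in Sections~\ref{S:crt}, \ref{S:local} and~\ref{S:omega}.

\section{Cores, Boltzmann samplers and graph limits}\label{S:comb}

Let $\cP$ be the class of $t$-connected partial $k$-trees with at least $k+1$ vertices. Every $G\in\cP$ is a spanning subgraph of a $k$-tree, called a \emph{host} of $G$. A $k$-tree with $k+\nu\ge k+1$ vertices is $k$-connected and has $k\nu+1$ fronts. The \emph{deficiency}
\[
\delta(G)=k|G|-\binom{k+1}2-e(G)\ge0
\]
is the number of edges of a host that are missing from $G$. If $G$ is obtained by gluing graphs $G_1,G_2$ with at least $k+1$ vertices each along a front, then
\begin{equation}\label{E:glue}
G\in\cP\iff G_1,G_2\in\cP,\qquad\text{and}\qquad\delta(G)=\delta(G_1)+\delta(G_2).
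\end{equation}
Indeed, the tree-width of $G$ is the larger of the two tree-widths. Deleting fewer than $t$ vertices leaves a vertex of the common front, and a path that leaves $G_i$ can be shortened through this front. For the last reason, gluing along a front does not change distances within $G_i$.

\subsection{A decomposition along fronts}

A \emph{rooted graph} is a graph $G\in\cP$ with a root $R$, which is either a single vertex or an ordered front. For a vertex set $C$, let $\partial C$ be the set of vertices outside $C$ with a neighbour in $C$. A component $C$ of $G-K$ is \emph{full} if $\partial C=K$. We call $G$ \emph{planted} if $R$ is a front and $G-R$ is connected and full. The set $V(G)\setminus R$ is then its \emph{interior}.

Let $K$ be a front with $R\not\subseteq K$, and let $U(K)$ be the component of $G-K$ containing the clique $R\setminus K$. We call $K$ \emph{active} if $U(K)$ is full. A \emph{branch at $K$} is a full component of $G-K$ other than $U(K)$, where $K$ is active. By \eqref{E:glue}, a branch $C$ at $K$ is the interior of a planted graph $G[C\cup K]$ with root $K$.

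\begin{lemma}\label{L:branch}
Let $C$ be a branch at $K$.
\begin{enumerate}
\item[(a)] If a front $K'$ meets $C$, then $K\setminus K'\subseteq U(K')$. The branches at $K'$ lie in $C$, and they are the same in $G$ as in the planted graph $G[C\cup K]$.
\item[(b)] Any other branch $C'$ contains $C$, is contained in $C$, or is disjoint from and not adjacent to $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The clique $K'$ lies in $C\cup K$, so it avoids $U(K)$. Hence $R\not\subseteq K'$ and $U(K)\subseteq U(K')$. Since $U(K)$ is full, the nonempty set $K\setminus K'$ lies in $U(K')$. Every other component of $G-K'$ therefore avoids $K$. Such a component either lies in $C$, or has no neighbour in $K'\cap C$ and is not full.

Finally, $U(K')\cap(C\cup K)$ is the component of $G[C\cup K]-K'$ that contains $K\setminus K'$. It is full exactly when $U(K')$ is, because the vertices of $K'\cap K$ are adjacent to $K\setminus K'$, while those of $K'\cap C$ have all their neighbours in $C\cup K$.

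(b) If $\partial C'$ meets $C$ or $\partial C$ meets $C'$, apply (a). Otherwise the distinct connected sets $C,C'$ are disjoint and not adjacent.
\end{proof}

A \emph{core} is a rooted graph without branches. The \emph{core of $G$} is obtained by deleting all maximal branches of $G$.

\begin{lemma}\label{L:bij}
Every rooted graph $G$ arises in exactly one way from a core $A$ by gluing a set of planted graphs onto each active front of $A$. Here $A$ is the core of $G$, and $G$ is planted if and only if $A$ is.
\end{lemma}

\begin{proof}
Let $G$ arise from any rooted graph $A$ by gluing planted graphs onto fronts not containing $R$. Let $K\not\supseteq R$ be a front of $A$. The components of $G-K$ are the interiors glued at $K$, together with the components of $A-K$, each enlarged by the interiors glued at fronts that meet it. Since fronts are cliques, this enlargement does not change the neighbourhood of a component. Thus $K$ is active in $G$ if and only if it is active in $A$. In that case the branches of $G$ at $K$ are the interiors glued at $K$ and the enlarged branches of $A$ at $K$.

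If $A$ is a core and we glue at active fronts, this observation and Lemma~\ref{L:branch}(a) show that the glued interiors are exactly the maximal branches of $G$.

Conversely, let $G$ be given. By Lemma~\ref{L:branch}(b) and \eqref{E:glue}, deleting its maximal branches leaves a graph $A\in\cP$, to which they are glued along fronts. By the observation, these fronts are active in $A$. A branch of $A$ would give a branch of $G$ that meets $A$, so $A$ is a core. The last assertion follows by applying the same description of components to $G-R$.
\end{proof}

Applying Lemma~\ref{L:bij} recursively encodes $G$ by a tree whose nodes carry cores. By Lemma~\ref{L:branch}, the non-root nodes are precisely the branches of $G$, ordered by inclusion.

Two planted cores will play a special role. The first is the \emph{simplex} $A_0=K_{k+1}$, which has $k$ active fronts. It is the only planted core with $\delta=0$, since a larger planted $k$-tree has a non-root vertex of degree $k$, and this vertex is a branch. The second, $A_1$, is $K_{k+2}$ with two disjoint edges removed, each joining a root vertex to a non-root vertex. It is a $k$-connected partial $k$-tree with $\delta=1$, and no front separates it.

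\subsection{Generating functions}

In a planted graph we label the non-root vertices, and in a vertex-rooted graph we label all vertices. Let $\nu$ be the number of labelled vertices and $a$ the number of active fronts. Note that $a,\delta\le k\nu$. For $q\ge0$, and with $0^0=1$, put
\[
F(x,q)=\sum_{G\text{ planted}}\frac{x^{\nu}q^{\delta}}{\nu!},\qquad
A(x,u,q)=\sum_{\text{planted cores}}\frac{x^{\nu}u^{a}q^{\delta}}{\nu!}.
\]
Define $F^\bullet$ and $A^\bullet$ in the same way for vertex-rooted graphs. For gluing, we fix an ordering of each active front of each labelled core. Lemma~\ref{L:bij} and \eqref{E:glue} give
\begin{equation}\label{E:fe}
F=A(x,e^F,q),\qquad F^\bullet=A^\bullet(x,e^F,q).
\end{equation}
For $q=0$ the first equation is $F=xe^{kF}$, the equation for $k$-trees in \cite{DS,DJS}.

Let $\rho=\rho(q)$ be the radius of convergence of $F(\cdot,q)$. There are $(k\nu+1)^{\nu-1}$ $k$-trees with a given root front and $\nu$ further vertices, and $(k\nu)^{\nu-1}$ of them are planted \cite{BP,DJS}. As every planted graph has a host,
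\[
(ek)^{-1}(1+q)^{-k}\le\rho(q)\le(ek)^{-1}=\rho(0).
\]
Also $(q/q')^k\rho(q)\le\rho(q')\le\rho(q)$ for $0<q<q'$, because $\delta\le k\nu$. Hence $\rho$ is continuous on $[0,\infty)$.

Differentiating \eqref{E:fe} shows that $e^F\partial_uA(x,e^F,q)<1$ for $0<x<\rho$. The simplex contributes $kxe^{kF}$ to the left side. Letting $x\uparrow\rho$, we obtain
\begin{equation}\label{E:lambda}
\tau:=F(\rho,q)\le 1+\log(1+q),\qquad\lambda:=u\,\partial_uA(\rho,u,q)\le1,\qquad\text{where }u:=e^\tau .
\end{equation}
From now on $u$ denotes this value. For $q=0$ we have $\tau=1/k$ and $\lambda=1$.

\subsection{Boltzmann sampler and spines}

The \emph{weight} of a graph is $w=\rho^\nu q^\delta/\nu!$. By \eqref{E:fe} and the standard rules of \cite{DFLS}, the following procedure draws a planted graph with probability $w/\tau$.
\begin{enumerate}
\item Draw a planted core with probability $wu^a/\tau$.
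\item Independently at each active front, glue a Poisson$(\tau)$ number of graphs produced by independent calls to the procedure.
\item Relabel uniformly at random.
\end{enumerate}
The symbol $\E$, applied to functions of $\nu,a,\delta$, refers to the core in step (1). The tree of cores is a Galton--Watson tree. Given the core, its offspring number $\xi$ is Poisson$(a\tau)$, so $\E\xi=\lambda$. A core together with the numbers of children at its active fronts is called a \emph{decoration}.

A \emph{step} is a planted core with a marked active front. A \emph{random step} has law $wu^a/\lambda$. A sequence of $h$ steps is glued into a \emph{spine} by identifying the marked front of each step with the root of the next. We write $K_0$ for the first root and $K_i$ for the $i$-th marked front. Each node at depth $h$ in the tree determines such a spine. Since an active front has on average $\tau$ children, every set $\mathcal S$ of spines of length $h$ satisfies
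\begin{equation}\label{E:spine}
\E\,\#\{\text{nodes with spine in }\mathcal S\}=\lambda^h\,\Pb(h\text{ independent random steps lie in }\mathcal S).
\end{equation}
A vertex that leaves the fronts $K_i$ never returns. At each random step a given vertex leaves with probability at least $\rho u^k/\lambda\ge\rho$, as one sees from the simplex alone. Therefore
\begin{equation}\label{E:leave}
\Pb(K_i\cap K_{i+j}\ne\emptyset)\le k(1-\rho)^j .
\end{equation}

\subsection{Graph limits}

The CRT $\CRT$ is the real tree coded by the Brownian excursion $\mathsf e$ of duration one, with the image of Lebesgue measure. Two compact metric probability spaces are close in the Gromov--Hausdorff--Prokhorov (GHP) sense if there are a correspondence of small distortion and a coupling of the measures that gives this correspondence probability close to one. Local weak convergence means that, for every $r$, the rooted subgraph induced by the vertices within distance $r$ of the root converges in distribution.

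We use the following result of Broutin and Marckert \cite[Theorems 1 and 3]{BM}. They prove convergence of the height and contour processes, which yields the GHP form.

\begin{theorem}\label{T:BM}
Let $T_N$ be uniform among the plane trees with $N$ nodes and a prescribed number of nodes of each outdegree. Suppose that the maximum outdegree is $o(\sqrt N)$. Suppose also that the empirical outdegree distribution converges, together with its second moment, to a law of mean $1$ and variance $\sigma^2\in(0,\infty)$. Then $\frac{\sigma}{2\sqrt N}T_N$, with the uniform measure, converges in distribution to $\CRT$ in the GHP sense.
\end{theorem}

\section{The size of the cores}\label{S:core}

Throughout this section, $I\subset[0,\infty)$ is a compact set on which $\tau$ and $\lambda$ are continuous functions of $q$. At first we only know that single points have this property.

\begin{proposition}\label{P:tail}
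There are $c_1,c_2>0$ such that, for all $q\in I$ and $L\ge0$, the planted or vertex-rooted graphs whose core has at least $L$ vertices have total weight at most $c_1e^{-c_2L}$.
\end{proposition}

We shall cut a graph with a large core into many pieces. The pieces belong to a family of finite total weight, so each large piece contributes a small factor.

\subsection{Ends and links}

An \emph{end} is a pair $(H,S)$, where $H\in\cP$ or $H=K_k$, and $S$ is an ordered front of $H$. The $\nu$ vertices outside $S$ are labelled, and the weight is again $\rho^\nu q^\delta/\nu!$. A \emph{link} $(H,S,S')$ is an end with a second ordered front $S'$, which may meet $S$. Ends and links are called \emph{pieces}.

To \emph{cap} an ordered front $(s_1,\dots,s_k)$ is to add a new clique $(r_1,\dots,r_k)$ and the edges $r_is_j$ for $i\le j$. This amounts to gluing $k$ hedra one after another, so it produces a graph in $\cP$ with the same deficiency. The vertex set of the cap determines the capped front and both orderings.

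Capping $S$ and rooting at the cap turns an end into a planted graph. For a link, we also cap $S'$ and join one more vertex $z$ to this second cap. In the resulting planted graph $H^+$, the set $\{z\}$ is a branch. We call the link \emph{tight} if the spine of $\{z\}$ in $H^+$ does not contain $p:=4k+3$ pairwise disjoint fronts $K_i$.

\begin{lemma}\label{L:pieces}
Let $\varepsilon(M)$ be the supremum over $q\in I$ of the total weight of all ends and tight links with $\nu\ge M$. Then $\varepsilon(0)<\infty$, and $\varepsilon(M)\to0$ as $M\to\infty$.
\end{lemma}

\begin{proof}
A piece can be recovered from the associated planted graph, with $z$ marked in the case of a link. That graph has at most $2k+1$ additional labelled vertices. Up to a factor $\rho^{-2k-1}$, it therefore suffices to bound the weight of planted graphs with $\nu\ge M$ and a marked node whose spine has no $p$ disjoint fronts. For ends we mark the root node.

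By \eqref{E:spine}, the planted graphs with a marked node at depth $h$ have total weight $\tau\lambda^h$. Apply \eqref{E:leave} with $j=\lfloor h/p\rfloor$ to consecutive members of $K_0,K_j,\dots,K_{(p-1)j}$. It shows that the graphs whose spine has no $p$ disjoint fronts have weight at most $\tau pk(1-\rho)^{\lfloor h/p\rfloor}$. This bound is summable in $h$, uniformly on $I$.

For fixed $h$, the weight of all marked graphs with $\nu\ge M$ equals $\tau\lambda^h$ minus a finite sum of continuous functions of $q$. It is thus continuous on $I$ and decreases to $0$ as $M\to\infty$. By Dini's theorem the convergence is uniform.
\end{proof}

\subsection{Cutting a graph into pieces}

Let $G$ be planted or vertex-rooted. Choose a host $\widehat G$ and an ordered front $S_0$ of $\widehat G$ containing $R$. We take $S_0=R$ in the planted case, and otherwise we put the root first.

A \emph{cone} is a pair $(S,X)$, where $S$ is an ordered front of $\widehat G$ and $X$ is a union of components of $\widehat G-S$ that avoid $S_0$. Starting from $(S_0,V(G)\setminus S_0)$, we split each cone with $X\neq\emptyset$ into at most $k$ \emph{children}, as follows.
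\begin{itemize}
\item If $\widehat G[X]$ is disconnected, partition its components into two nonempty groups $X_1,X_2$. The children are $(S,X_1)$ and $(S,X_2)$.
\item If $\widehat G[X]$ is connected, exactly one $v\in X$ forms a hedron of $\widehat G$ with $S$. The children are $(S-s+v,X_s)$ for $s\in S$. Here $X_s$ is the union of those components of $\widehat G[X-v]$ whose neighbourhood is $S-s+v$.
\end{itemize}
Suppose that $(S',X')$ equals $(S,X)$ or descends from it. Let $H$ be the graph $G[S\cup(X\setminus X')]$ with $S$ and $S'$ completed to cliques. Completing these sets in $G$ gives a graph between $G$ and $\widehat G$, which lies in $\cP$. So $(H,S,S')$ is a link by \eqref{E:glue}.

\begin{lemma}\label{L:tight}
If $X'$ contains a vertex of the core of $G$, then this link is tight.
\end{lemma}

\begin{proof}
Suppose not. The sets $S,S'$ and their caps have at most $4k$ vertices together, so three pairwise disjoint fronts of the spine avoid all of them. Rename these fronts $K_1,K_2,K_3$, and let $C_1\supset C_2\supset C_3\ni z$ be the corresponding branches of $H^+$. Then $K_2\subseteq C_1$ and $K_3\subseteq C_2$.

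The set $S$ with its cap is connected and contains the root of $H^+$, so it avoids $C_1$. The set $S'$ with its cap and $z$ is connected, so it lies in $C_3$. Hence all vertices of
\[
W=(C_1\cup K_1)\setminus C_3
\]
belong to $X\setminus(X'\cup S')$, and they have the same neighbours in $G$ as in $H^+$. Put $V_i=(C_i\cap V(H))\cup X'$. In $G$ we have $\partial V_i\subseteq K_i$, and the set $V_i\cup K_i\subseteq X$ avoids $R$.

A shortest path in $G$ from $R$ to $K_1$ avoids $V_1\supseteq K_2$. Thus $K_1$ lies in the root component of $G-K_2$. In $H^+$, the root component of $H^+-K_2$ is full and contains $K_1$, by Lemma~\ref{L:branch}(a). So each vertex of $K_2$ is joined to $K_1$ by a path through this component. Stopped at its first vertex in $K_1$, the path stays in $W$, and is therefore a path of $G$. Hence $K_2$ is active in $G$.

Likewise, each vertex of $K_2$ is joined to $K_3$ by a path through $C_2$. Stopped at its first vertex in $K_3$, this path also stays in $W$. So the component $C$ of $G-K_2$ containing $K_3$ is full. It lies in $V_2$ and avoids $R$, so it is a branch of $G$. Since $G$ is connected, every vertex of $X'$ is joined to $K_3$ within $V_3\cup K_3$, and this set avoids $K_2$. Thus $X'\subseteq C$, contrary to the assumption on $X'$.
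\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tail}]
Fix $M\ge1$. Call a cone $(S,X)$ \emph{heavy} if $X$ contains more than $kM$ vertices of the core of $G$, and \emph{light} otherwise. We may assume that $L>kM+k$, since only finitely many cores are smaller and their contribution is bounded on $I$. Then the initial cone is heavy.

A \emph{stage} starts at a heavy cone $(S,X)$. We move down to the heavy child as long as there is exactly one such child and fewer than $M$ core vertices of $X$ have been left behind. Let $(S',X')$ be the cone at which we stop. The stage records:
\begin{itemize}
\item the link between $(S,X)$ and $(S',X')$, which is tight by Lemma~\ref{L:tight};
\item the type of the split of $(S',X')$, with its vertex $v$ if there is one;
\item for each light child $(S'',X'')$, the end $G[S''\cup X'']$ with $S''$ completed.
\end{itemize}
Each heavy child starts a new stage. Beginning with the initial cone, we obtain a plane tree of $J$ stages.

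The link of a stage has at most $M+1+(k-1)kM$ core vertices outside $S$. The vertex $v$ and the light children contain at most $1+k^2M$. So a stage accounts for at most $3k^2M$ core vertices, and
\[
J\ge(L-k)/(3k^2M).
\]
A stage with at most one successor has a piece with $\nu\ge M$. With one successor this piece is the link, and with no successor it is one of the ends. In a rooted tree, fewer than half of the nodes have two or more children. Hence at least $J/2$ pieces have $\nu\ge M$. The total number of pieces is at most $(k+1)J$.

Let $G'\subseteq\widehat G$ be obtained from $G$ by completing $S_0$ and the set $S'$ or $S'+v$ of each stage. This adds at most $(J+1)\binom{k+1}2$ edges. The graph $G'$ is glued along fronts from the recorded pieces and the hedra $S'+v$. By \eqref{E:glue}, $\delta(G')$ is the sum of the deficiencies of the pieces, so
\[
q^{\delta(G)}\le(1+q)^{(J+1)\binom{k+1}2}\prod_{\text{pieces}}q^{\delta}.
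\]
The labelled vertices outside $S_0$ are partitioned among the pieces and the vertices $v$. Each vertex $v$, and each labelled vertex of $S_0$, contributes a factor $\rho\le1$.

The graph $G$ is determined by these labelled objects, the tree of stages with its types, and the set of added edges. The last two items, and the choice of $\lceil J/2\rceil$ pieces with $\nu\ge M$, allow at most $c_3^J$ possibilities, where $c_3$ depends only on $k$. Take $M$ so large that $\varepsilon(M)\le1$. By the product rule for exponential generating functions, the weight to be bounded is at most
\[
\sum_{J\ge(L-k)/(3k^2M)}c_4^J\,\big(1+\varepsilon(0)\big)^{(k+1)J}\,\varepsilon(M)^{J/2},
\]
where $c_4$ depends only on $k$ and $I$. By Lemma~\ref{L:pieces}, we can choose $M$ so that the $J$-th term is at most $2^{-J}$.
\end{proof}

\subsection{Criticality}

\begin{lemma}\label{L:crit}
For every $q\ge0$ we have $\lambda=1$, and both $A$ and $A^\bullet$ converge at a point whose three coordinates are strictly larger than those of $(\rho,u,q)$. The function $\tau$ is continuous on $[0,\infty)$.
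\end{lemma}

\begin{proof}
The graphs with a given core have total weight $wu^a$, where $w$ and $a$ refer to the core. Since $a,\delta\le k\nu$, Proposition~\ref{P:tail} gives $\eta>0$ such that
\begin{equation}\label{E:beyond}
A\text{ and }A^\bullet\text{ converge at }(1+\eta)\cdot(\rho(q),u(q),q)\text{ for all }q\in I.
\end{equation}
For $q>0$, take $I=\{q\}$ to obtain the convergence claim. If $\lambda<1$, the implicit function theorem applied to \eqref{E:fe} would continue $F(\cdot,q)$ analytically at $\rho$, contradicting Pringsheim's theorem. So $\lambda=1$, and we already know this for $q=0$.

Now let $q_j\to q$. By \eqref{E:lambda} the sequence $u(q_j)$ is bounded. By Fatou's lemma and the continuity of $\rho$, each of its limit points $u'$ satisfies $u'\ge u(q)$ and $u'\partial_uA(\rho(q),u',q)\le1$. The last expression is strictly increasing in $u'$ and equals $1$ at $u(q)$. Hence $u'=u(q)$, and $\tau$ is continuous.

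We may therefore take $I=[0,1]$ in \eqref{E:beyond}. For small $q>0$, the point in \eqref{E:beyond} is coordinatewise larger than $(\rho(0),u(0),0)$. This proves the convergence claim at $q=0$.
\end{proof}

In particular, the Galton--Watson tree is critical. Moreover $F^\bullet(\rho,q)<\infty$, so we can sample vertex-rooted graphs with probability $w/F^\bullet(\rho,q)$. To do so, draw the first core from the vertex-rooted cores with probability proportional to $wu^a$, and continue as before.

Lemma~\ref{L:crit} also has the following consequences for $q$ in any compact set. The sizes of the random cores, the size of a random step, and the offspring numbers have uniformly bounded exponential moments. Their laws and moments depend continuously on $q$. Finally,
\begin{equation}\label{E:smallq}
\E[\nu^2\mathbf 1_{\delta\ge1}]=O(q),\qquad\Pb(\text{the core is }A_1)\asymp q,\qquad\Pb(\text{the core is }A_0)\asymp1,
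\end{equation}
where we fix one labelling of $A_1$.

\begin{proof}[Proof of Theorem~\ref{T:count}]
Take $q=1$. By Lemma~\ref{L:crit}, the equation $F=A(x,e^F,1)$ satisfies the smooth implicit-function schema at $(\rho,\tau)$, and all coefficients of $F$ of positive degree are positive. Hence $\rho$ is the only dominant singularity of $F$, and it is of square-root type \cite[Theorem VII.3]{FS}. The function $A^\bullet$ is analytic at $(\rho,u,1)$. There $\partial_uA^\bullet>0$, because a vertex-rooted hedron has an active front. So $F^\bullet$ has a singularity of the same type, and $n|\cP_n|/n!=[x^n]F^\bullet\sim g\,n^{-3/2}\rho^{-n}$ for some $g>0$.
\end{proof}

\section{Proof of Theorem~\ref{T:crt}}\label{S:crt}

\subsection{Prescribing the number of edges}

\begin{lemma}\label{L:mu}
The function $\mu(q)=\E\delta/\E\nu$ is an increasing homeomorphism from $[0,\infty)$ onto $[0,k-\alpha_0)$.
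\end{lemma}

\begin{proof}
The function $\mu$ is continuous, vanishes at $0$ and is positive elsewhere. For $q>0$, consider the system $\tau=A(\rho,e^\tau,q)$, $\lambda=1$. Its Jacobian with respect to $(\rho,\tau)$ is $\partial_xA\cdot(u\partial_u)^2A>0$, so $\rho$ and $\tau$ are analytic in $q$. Differentiating the first equation gives $\mu=-d\log\rho/d\log q$. The function $-\log\rho=\limsup_\nu\nu^{-1}\log[x^\nu]F$ is convex in $\log q$. Thus $\mu$ is nondecreasing, analytic and nonconstant, and hence strictly increasing.

Its limit is $\mu(\infty)=\lim_{q\to\infty}(-\log\rho)/\log q$. This is at most $k-\alpha_0$, since $\delta\le(k-\alpha_0)\nu+O(1)$. It is at least $\delta/\nu$ for every planted graph, since $\rho^\nu q^\delta/\nu!\le1+\log(1+q)$ by \eqref{E:lambda}. Completing and capping a front of a host makes any graph of $\cP$ planted, and adds only $O(1)$ vertices and edges. So it remains to find arbitrarily large $G\in\cP$ with at most $\alpha_0|G|$ edges.

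For $t=1$ take paths. For $t\ge2$ we use Meredith's construction \cite{Mer}. We maintain a $t$-regular $t$-connected graph with a vertex $v$ such that the tree-width is at most $t$, even after completing the neighbourhood $\{s_1,\dots,s_t\}$ of $v$. Start with $K_{t,t}$. Replace $v$ by vertices $r_1,\dots,r_t$, with edges $r_is_i$, and add $t-1$ \emph{inner} vertices adjacent to all $r_i$. Any inner vertex is the next $v$. The degrees are preserved. So is the condition on the tree-width, since the $r_i$ fit into a cap of size $t$.

To check the connectivity, delete at most $t-1$ vertices. If these are the inner vertices, what remains is the old graph minus $v$, with pendant vertices attached. Otherwise the surviving new vertices induce a connected graph. Contracting it gives the old graph with at most $t-1$ vertices and edges deleted in total. In both cases the result is connected.
\end{proof}

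Let $m$ be as in Theorem~\ref{T:crt}, and put $s=kn-\binom{k+1}2-m$ and $\ell=n-k$. For large $n$, define $q_n$ by $\mu(q_n)=s/\ell$. Then $q_n\to q(\alpha):=\mu^{-1}(k-\alpha)$. Let $\mathsf G$ be the vertex-rooted Boltzmann graph with parameter $q_n$. Let $\cE_n$ be the event that $\mathsf G$ has $n$ vertices and deficiency $s$. Given $\cE_n$, and with its root forgotten, $\mathsf G$ is distributed as $\sP_{n,m}$.

\begin{lemma}\label{L:poly}
There is $c>0$ such that $\Pb(\cE_n)\ge cn^{-k-5/2}$ for all large $n$.
\end{lemma}

\begin{proof}
Giving the labels $1,\dots,k$ to the root of a planted graph with $\nu=\ell$ produces a graph on $n$ vertices, which we root at $1$. This map is injective and multiplies weights by a factor of order $n^{-k}$. So it suffices to show that the planted Boltzmann graph has $(\nu,\delta)=(\ell,s)$ with probability at least $cn^{-5/2}$. By the cycle lemma, this probability equals
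\[
\sum_{N=1}^{\ell}\frac1N\,\Pb\Big(\sum_{i\le N}\xi_i=N-1,\ \sum_{i\le N}\nu_i=\ell,\ \sum_{i\le N}\delta_i=s\Big),
\]
where the $(\xi_i,\nu_i,\delta_i)$ come from independent decorations. It is therefore at least $1/n$ times the probability of the displayed event when $N$ is an independent Poisson variable of mean $\theta=\ell/\E\nu\asymp n$.

With this choice, the numbers of copies of the different cores are independent Poisson variables. The sums $\sum\nu_i$, $\sum\delta_i$ and $\tau\sum a_i$ have means $\ell$, $s$ and $\theta$. Let $Z_0,Z_1$ count the copies of $A_0,A_1$. Let $Y=(Y_1,Y_\nu,Y_a,Y_\delta)$ be the sum of $(1,\nu,a,\delta)$ over all remaining cores, each of which has $\delta\ge1$. By \eqref{E:smallq}, we have $s\asymp\theta q_n$, $\E Z_1\asymp s$ and $\E Z_0\asymp n$, and the coordinates of $Y$ have means and variances $O(s)$.

By Chebyshev's inequality, $Y$ is within $O(\sqrt s)$ of its mean with probability at least $1/2$. The conditions on $\sum\delta_i$ and $\sum\nu_i$ then require
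\[
Z_1=s-Y_\delta,\qquad Z_0=\ell-Y_\nu-2Z_1,
\]
and these values are within $O(\sqrt s)$ of $\E Z_1$ and $\E Z_0$. If $s$ exceeds a suitable constant, Stirling's formula shows that they are taken with probability at least $cs^{-1/2}n^{-1/2}\ge c'/n$. For smaller $s$ we require $Y=0$ and $Z_1=s$ instead, which has probability bounded away from zero. The value required of $Z_0$ is then within $O(1)$ of its mean.

In both cases, $N$ and $\tau\sum a_i$ are within $O(\sqrt n)$ of $\theta$. Given the cores, $\sum\xi_i$ is Poisson with mean $\tau\sum a_i$. So it equals $N-1$ with probability at least $cn^{-1/2}$. Multiplying the bounds proves the lemma.
\end{proof}

\subsection{Distances along a spine}

Let $D_h$ be the distance between the sets $K_0$ and $K_h$ in a spine of independent random steps.

\begin{lemma}\label{L:dist}
There is a continuous function $\gamma:[0,\infty)\to(0,\infty)$ with $\gamma(0)=1/(kH_k)$ and the following property. For every $\epsilon>0$ there are $c,c'>0$ such that
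\[
\Pb(|D_h-\gamma(q)h|>\epsilon h)\le c'e^{-ch}\qquad\text{for all }h\ge1.
\]
The constants may be chosen uniformly for $q$ in a compact set.
\end{lemma}

\begin{proof}
Every path from $K_0$ to $K_{h+j}$ meets the clique $K_h$. Hence
\begin{equation}\label{E:add}
D_h+D_j'\le D_{h+j}\le D_h+D_j'+1,
\end{equation}
where the distance $D_j'$ from $K_h$ to $K_{h+j}$ is an independent copy of $D_j$. By Fekete's lemma, $\gamma=\lim\E D_h/h$ exists and satisfies $\E D_h\le\gamma h\le\E D_h+1$. Since $D_h$ is at most the total size of the steps, $\E D_h$ is continuous in $q$. So $\gamma$ is continuous, being a uniform limit. It is positive because $K_0\cap K_k=\emptyset$ with positive probability.

Cut the spine into blocks of a fixed length $b>4/\epsilon$ and a shorter remainder. By \eqref{E:add}, $D_h$ differs by at most $h/b$ from the sum of the distances across these parts. The distances across the blocks are independent and identically distributed, with mean within $1$ of $\gamma b$. They and the distance across the remainder have uniformly bounded exponential moments. Chernoff's bound gives the tail estimate.

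For $q=0$, each step replaces a uniformly chosen vertex of the current front by a vertex adjacent to the whole front. Thus $D_h$ first becomes $1$ when all $k$ original vertices have been replaced. At that moment every vertex of the front has distance $1$ from $K_0$, and the process starts afresh. The waiting time is that of the coupon collector, with mean $kH_k$. Hence $\gamma(0)=1/(kH_k)$, in agreement with \cite{DJS}.
\end{proof}

\subsection{Convergence to the CRT}\label{ss:end}

Let $\sT$ be the tree of cores of $\mathsf G$, with root $o$ and $N$ further nodes. In depth-first order, the decorations of these nodes are the first $N$ terms of an independent and identically distributed sequence $X_1,X_2,\dots$. For a node $x\ne o$, let $C_x$ be its branch and $K_x=\partial C_x$. In what follows, $\gamma$, $\sigma^2=\operatorname{Var}\xi$ and the moments of a decoration are evaluated at the limit $q(\alpha)$. Note that $0<\sigma^2<\infty$.

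Fix $\epsilon>0$. We claim that, given $\cE_n$, the following hold with high probability.
\begin{enumerate}
\item[(i)] Every core has at most $\log^2n$ vertices, and every node has at most $\log^2n$ children.
\item[(ii)] Let $f$ be one of $\nu$, $\delta$, $\xi^2$, or $\mathbf 1_{\xi=j}$ for a fixed $j$. The average of $f(X_i)$ over any subinterval of $[1,n]$ of length at least $n^{1/4}$ is within $\epsilon$ of $\E f$.
\item[(iii)] If $x\ne o$ and $y$ is a descendant of $x$ at tree distance $h\ge n^{1/4}$, then $|d_{\mathsf G}(K_x,K_y)-\gamma h|\le\epsilon h$.
\end{enumerate}
On $\cE_n$ we have $N\le n$. So by Lemma~\ref{L:poly} it suffices to show that, without conditioning, a violation among the first $n$ nodes, or with $x$ at depth at most $n$, has probability $O(n^{-b})$ for every $b$. For (i) this follows from the exponential moments. For (ii), truncate according to (i) and use Hoeffding's inequality. For (iii), use \eqref{E:spine} with $\lambda=1$ and Lemma~\ref{L:dist}. They bound the expected number of violating pairs by $O(n)\sum_{h\ge n^{1/4}}e^{-ch}$.

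By (i) we have $N\ge n/\log^2n-1$. Since $\epsilon$ is arbitrary, (ii) then gives $N/n\to1/\E\nu$ in probability.

\medskip\noindent\emph{The tree.}
Condition on the decoration of $o$ and on the multiset of the other decorations. These data determine whether $\cE_n$ occurs, and all decorated plane trees compatible with them are equally likely. List the multiset in a fixed order, and number the nodes accordingly, breaking ties uniformly at random. All labelled trees with the resulting degrees have the same number of plane embeddings with root $o$. So $\sT$, as an unrooted labelled tree, is uniform with its prescribed degrees.

Delete a prescribed leaf other than $o$, root the tree at the neighbour of this leaf, and order all children at random. The result is a uniform plane tree with prescribed outdegrees. These are the original outdegrees, except that one leaf is missing and the outdegree of $o$ has dropped by one. By (i) and (ii), the hypotheses of Theorem~\ref{T:BM} hold in probability. Therefore, given $\cE_n$,
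\begin{equation}\label{E:tree}
\frac{\sigma\sqrt{\E\nu}}{2\sqrt n}\,\sT\xrightarrow{d}\CRT
\end{equation}
in the GHP sense. In particular, $\sT$ has diameter $O_p(\sqrt n)$.

\medskip\noindent\emph{The metric.}
For a vertex $v$ of $\mathsf G$, let $\pi(v)$ be the node in whose core $v$ is a labelled vertex. The map $\pi$ is onto. Let $x=\pi(v)$ and $y=\pi(v')$ have last common ancestor $x\wedge y$. If $x\ne x\wedge y$, let $x'$ be the child of $x\wedge y$ towards $x$, and put $\Delta_x=d_{\mathsf G}(K_{x'},K_x)$. Otherwise put $\Delta_x=0$. Define $y'$ and $\Delta_y$ in the same way.

A path from $v$ to $v'$ meets $K_x$ by the time it first leaves $C_{x'}$, which it does through $K_{x'}$. The same holds from the other end. These two segments share no edge, as $C_{x'}$ and $C_{y'}$ are disjoint and not adjacent. Conversely, two geodesics realizing $\Delta_x$ and $\Delta_y$ can be joined to each other and to $v,v'$ within three cores. By (i),
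\[
\Delta_x+\Delta_y\le d_{\mathsf G}(v,v')\le\Delta_x+\Delta_y+3\log^2n .
\]
We estimate $\Delta_x$ and $\Delta_y$ by (iii) for long spines and by (i) for short ones. This gives, uniformly in $v,v'$,
\begin{equation}\label{E:metric}
|d_{\mathsf G}(v,v')-\gamma\,d_{\sT}(x,y)|\le\epsilon\,d_{\sT}(x,y)+O(n^{1/4}\log^2n).
\end{equation}

\medskip\noindent\emph{The measure.}
The image under $\pi$ of the uniform measure gives each node the mass $\nu/n$. Cut the depth-first order into intervals of length between $n^{1/4}$ and $2n^{1/4}$. By (i) and (ii), this image measure and the uniform measure on $\sT$ can be coupled so that the two nodes lie in the same interval with probability $1-O(\epsilon)-o(1)$.

The tree distances between consecutive nodes sum to at most $2N$. Hence only $O(n^{2/3})$ intervals have diameter larger than $n^{1/3}$, and they contain $O(n^{11/12})$ nodes. The coupled nodes are therefore within distance $n^{1/3}$ with probability $1-O(\epsilon)-o(1)$.

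\medskip
Together with \eqref{E:metric}, this shows that the GHP distance between $n^{-1/2}\mathsf G$ and $\gamma n^{-1/2}\sT$ tends to zero in probability. By \eqref{E:tree}, the limit theorem holds with
\[
\kappa(\alpha)=\frac{\sigma\sqrt{\E\nu}}{2\gamma}\qquad\text{evaluated at }q=q(\alpha).
\]
This function is positive and continuous. For $\alpha=k$ we have $q=0$, so that $\nu=1$ and $\xi$ is Poisson$(1)$. Hence $\kappa(k)=kH_k/2$.

For $\sP_n$, take $q_n=1$ and let $\cE_n$ be the event $|\mathsf G|=n$. Its probability is of order $n^{-3/2}$ by Theorem~\ref{T:count}, and the argument above applies unchanged. By (ii), the deficiency is $(\mu(1)+o_p(1))n$. Thus $\alpha_*=k-\mu(1)$, which lies in $(\alpha_0,k)$ by Lemma~\ref{L:mu}. \qed

\section{Proof of Theorem~\ref{T:local}}\label{S:local}

We keep the setting of Subsection~\ref{ss:end}, for either model, and use fringe subtrees in the sense of Aldous \cite{AldF}. Let $\varphi\le k\nu$ be the number of fronts of a planted core other than its root. The simplex shows that $\E\varphi>0$.

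We first construct $\sP_{\infty,\alpha}$, with parameter $q(\alpha)$. Draw a planted core from the law of step (1) of the sampler, biased by $\varphi$, and distinguish a uniform non-root front in it. Glue its root to the marked front of a random step, glue the root of that step to the marked front of a further independent step, and continue indefinitely. Finally, at every active front of each of these cores, glue an independent Poisson$(\tau)$ number of planted Boltzmann graphs. The distinguished front is the root of $\sP_{\infty,\alpha}$.

The part of this graph that hangs from the $j$-th step is almost surely finite. The distance from the distinguished front to the root of the $j$-th step is at least a copy of $D_j$. It is nondecreasing in $j$, and it tends to infinity almost surely by Lemma~\ref{L:dist}. Hence the infinite graph is locally finite, and it is an increasing union of members of $\cP$.

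Every front of $\mathsf G$ either lies in the core of $o$, or is a non-root front in the core of exactly one other node. The proof of (ii) applies to $f=\varphi$. So, given $\cE_n$, the number of fronts is $(\E\varphi+o_p(1))N$.

Fix $j\geq 1$. A \emph{pattern} is a finite decorated plane tree $T$ with a marked node at depth $j$ and a marked non-root front in the core of that node. Let $p(T)$ be the Galton--Watson probability of $T$ at $q(\alpha)$. The subtree of $\sT$ at the $i$-th node equals $T$ exactly when $X_i,\dots,X_{i+|T|-1}$ is the depth-first sequence of $T$. These events are independent as $i$ runs through a residue class modulo $|T|$. By Hoeffding's inequality and the polynomial lower bound on $\Pb(\cE_n)$, the tree $T$ occurs $(p(T)+o_p(1))N$ times.

Now choose a uniform front of $\mathsf G$, and consider the subtree at the $j$-th ancestor of its node. With the node and the front marked, this subtree equals a given pattern with probability $p(T)/\E\varphi+o(1)$. By \eqref{E:spine} and $\lambda=1$, the numbers $p(T)/\E\varphi$ sum to $1$ over all patterns. So the pattern converges in total variation. By \eqref{E:spine} and the independence properties of the Poisson law, the limiting pattern codes the part of $\sP_{\infty,\alpha}$ that hangs from the $j$-th step.

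If the marked front of a pattern has distance more than $r$ from the root front of the pattern, then the pattern determines its $r$-neighbourhood. The limiting probability of this event tends to $1$ as $j\to\infty$. Hence the $r$-neighbourhoods converge in distribution for every $r$. \qed

\section{Proof of Proposition~\ref{P:omega}}\label{S:omega}

Each graph $G$ in question is a $3$-tree $\widehat G$ minus an edge $vv'$. The common neighbours of $v$ and $v'$ in $\widehat G$ induce a tree, and we mark one of its vertices. Each $G$ arises from at least one and at most $n^3$ such marked objects.

Every edge $yy'$ of this tree gives two fronts $vyy'$ and $v'yy'$. The rest of $\widehat G$ consists of planted $3$-trees glued onto these fronts. The hedron $vv'yy'$ is not present in $G$. So the condition on $G$ says that each of these fronts carries at most two planted $3$-trees, and that within them every non-root front carries at most one more.

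Such planted $3$-trees have generating function $B=x(1+B)^3$, with radius of convergence $4/27$ and $B(4/27)=1/2$. With $v$, $v'$ and the marked vertex unlabelled, the marked objects have generating function $e^Y-1$, where
\[
Y=\zeta(x)e^Y,\qquad\zeta(x)=x\big(1+B+B^2/2\big)^2 .
\]
Now $\zeta(4/27)=169/432>1/e$. Hence $\zeta(\varrho)=1/e$ for some $\varrho<4/27$. The composition is supercritical and aperiodic, so $[x^n]e^Y\asymp n^{-3/2}\varrho^{-n}$; see \cite[Section VI.9]{FS}.

Suppose that one of the glued $3$-trees has $i$ interior vertices. Replacing them by a single distinguished vertex shows that such objects of size $n$ contribute at most
\[
[x^i]B\cdot n\,[x^{n-i+1}]e^Y=O\big(n\,\varrho^{-n}(27\varrho/4)^i\big)
\]
to $[x^n]e^Y$. Since $27\varrho/4<1$, with high probability $G$ has a representation in which all glued $3$-trees have $O(\log n)$ vertices. The vertices $v,v'$ and their common neighbours are pairwise within distance $2$ in $G$. So the diameter of $G$ is $O(\log n)$. \qed

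\end{document}
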